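\documentclass[11pt,letterpaper]{amsart}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\hH}{\widehat H}
\newcommand{\oV}{\overline V}
\newcommand{\one}{\mathbf 1}
\newcommand{\mult}{\mathfrak m}
\DeclareMathOperator{\Ran}{Ran}

\title[Ten Martini Problem for $C^1$ potentials]{Ten Martini Problem for $C^1$ Potentials\\ in the Positive Lyapunov Exponent Regime}
\author{Claude}
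\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every irrational frequency and every $C^1$ potential, a one-frequency Schr\"odinger operator has zero Lyapunov exponent and purely absolutely continuous spectrum on the interior of its spectrum. In particular, positive Lyapunov exponent implies Cantor spectrum. This removes analyticity from the supercritical Ten Martini theorem of Ge--Jitomirskaya--You. As an application, every nonconstant $C^1$ potential has infinitely many open gaps.
\end{abstract}
\maketitle

\section{Introduction}
Let $\alpha\in\R\setminus\Q$, let $v:\T\to\R$ be continuous, and let
\[
(H_{v,\alpha,x}u)_m=u_{m+1}+u_{m-1}+v(x+m\alpha)u_m,\qquad m\in\Z.
\]
These operators have a common spectrum $\Sigma_{v,\alpha}$, without isolated points. We write $L(E)$ for the Lyapunov exponent of the cocycle $(\alpha,S_E^v)$, where
\[
S_E^v(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
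\]
The Ten Martini Problem, solved by Avila--Jitomirskaya \cite{AJ}, was to show that $\Sigma_{v,\alpha}$ is a Cantor set for $v=2\lambda\cos2\pi x$, $\lambda\ne0$, and every irrational $\alpha$. For other potentials, the basic question is when the spectrum can contain an interval.

For analytic potentials there has been much recent progress. Ge--Jitomirskaya--You proved Cantor spectrum for Type I operators \cite{GJY1}. The labelled gaps of these operators were shown to be open in the supercritical regime by Li--Xu--Zhou \cite{LXZ}, and in the subcritical regime by Ge \cite{Ge} and Li \cite{Li}. Ge--Jitomirskaya--You \cite{GJY2} then proved Cantor spectrum for all analytic potentials with positive Lyapunov exponent, at every irrational frequency. Han--Schlag--Yang \cite{HSY} gave another proof for Diophantine frequencies; the result for almost every frequency is due to Goldstein--Schlag \cite{GS}.

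These proofs depend on analyticity, through Avila's acceleration \cite{Av}, the dual center dynamics, or subharmonic large deviation estimates. Without analyticity, Cantor spectrum is known for cosine-like $C^2$ potentials at large coupling and Diophantine frequency \cite{Sin,WZ,FV,GWX}, for generic continuous potentials \cite{ABD}, and for classes of monotone potentials \cite{JS}. Our result needs one continuous derivative, and no condition on the shape of $v$, the coupling, or the irrational frequency.

\begin{theorem}\label{thm:main}
Let $\alpha\in\R\setminus\Q$ and $v\in C^1(\T,\R)$. If an open interval $J$ is contained in $\Sigma_{v,\alpha}$, then $L=0$ on $J$, and for every $x$ the spectrum of $H_{v,\alpha,x}$ in $J$ is purely absolutely continuous.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\alpha\in\R\setminus\Q$ and $v\in C^1(\T,\R)$.
\begin{enumerate}
\item The set $\{E\in\Sigma_{v,\alpha}:L(E)>0\}$ is nowhere dense.
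\item If $L>0$ Lebesgue almost everywhere on $\Sigma_{v,\alpha}$, or if $H_{v,\alpha,x}$ has no absolutely continuous spectrum for some $x$, then $\Sigma_{v,\alpha}$ is a Cantor set.
\item If $v$ is not constant, then $\Sigma_{v,\alpha}$ has infinitely many gaps.
\end{enumerate}
\end{corollary}

For example, (2) gives Cantor spectrum for the large Gevrey potentials of Eliasson \cite{El} and Klein \cite{Kl}.

Absolutely continuous intervals are not expected to be removable from the statement, since Argentieri--Avila \cite{AA} have announced analytic examples. We make no claim about individual labels: infinitely many gaps can collapse even for supercritical analytic potentials \cite{LWWZ}. The theorem fails with several frequencies \cite{GSV} and for the singular potential of the Maryland model \cite{Si85}. We do not know whether it holds for Lipschitz potentials.

\subsection{Brief review and new ingredients}
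The mechanism that creates gaps at positive Lyapunov exponent goes back to Sinai \cite{Sin} and was developed in \cite{GS,HSY}. An increasing and a decreasing eigenvalue curve $x\mapsto E_j(x)$ cannot cross, because of the Wronskian, so they must turn around. The difficulty is that other curves may cover the resulting gap. For analytic $v$, their number is controlled by the acceleration or by counting zeros of determinants. Neither tool is available for $v\in C^1$.

We replace the acceleration by a real-variable quantity. Let $\oV$ be the time average of $\partial_xH_{v,\alpha,x}$ under the Schr\"odinger evolution, let $\tau$ be the trace per site, and set
\begin{equation}\label{eq:nu}
\int f\,d\nu=\tau\bigl(f(H)\,|\oV|\bigr),\qquad \mult(E)=\frac{d\nu}{dE}(E).
\end{equation}
Informally, the \emph{multiplicity} $\mult(E)$ counts the eigenvalue curves through the level $E$, modulo translations. The averaging is the one familiar from the Kubo formula \cite{BES}.

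We rescale energy and phase by a continued fraction denominator $q$, near a typical energy with $L>0$. (Rescaling at Lebesgue points was used in the absolutely continuous regime in \cite{ALS}.) Since $v$ is $C^1$, the limit is a linear pencil $A+tD$. We show that $A$ and $D$ commute, so the eigenvalue curves become straight lines, and that the multiplicity bounds their number. For every irrational $\alpha$, we then find two lines of opposite slopes that cross at spatial distance $o(q)$. The resulting splitting is at least $e^{-o(q)}$, whereas the interaction with all distant states is $O(e^{-cq})$. A lemma on Hermitian pencils shows that the average multiplicity drops on some tiny interval. If we start from an energy of almost minimal multiplicity in an interval of spectrum, this is a contradiction.

\subsection{Organization of the paper}
Section~2 defines $\nu$ and selects a set of typical energies. Section~3 proves resolvent bounds near these energies, and Section~4 describes the scaling limit. The crossing is constructed in Section~5. Section~6 proves the drop in multiplicity and the main results. The lemma on pencils is in the appendix.

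\subsection*{AI Statement}
This paper was written by an AI system and has not been refereed.

\section{Preliminaries}
Write $H_x=H_{v,\alpha,x}$, $\Sigma=\Sigma_{v,\alpha}$ and $\Lambda=\sup|v'|$. Let $H_x^B$ be the restriction of $H_x$ to an interval $B\subset\Z$. With $(Tu)_m=u_{m+1}$ we have $H_{x+\alpha}=TH_xT^{-1}$. Let $V_x=\partial_xH_x$ be multiplication by $v'(x+m\alpha)$. As $t\to0$, uniformly in $x$,
\begin{equation}\label{eq:C1}
\|H_{x+t}-H_x-tV_x\|=o(t),\qquad \|V_{x+t}-V_x\|=o(1).
\end{equation}

A \emph{denominator} is the denominator $q$ of a convergent $p/q$ of $\alpha$. If $q'$ is the preceding one, then
\begin{equation}\label{eq:cf}
|\alpha-p/q|<q^{-2},\qquad \|q'\alpha\|_\T<\frac1q,\qquad
\|m\alpha\|_\T>\frac1{2q}\quad(0<|m|<q).
\end{equation}

Bounded measurable families $Y=(Y_x)$ with $Y_{x+\alpha}=TY_xT^{-1}$ form a von Neumann algebra with finite trace and $L^2$ norm
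\[
\tau(Y)=\int_\T\langle\delta_0,Y_x\delta_0\rangle\,dx,\qquad \|Y\|_2^2=\tau(Y^*Y).
\]
The density of states is given by $\int f\,dN=\tau(f(H))$. It has no atoms, and $N$ also denotes its distribution function. The Thouless formula reads $L(z)=\int\log|z-s|\,dN(s)$; see \cite{DF}. It implies that $L(E+i\eta)\geq L(E)$, and that $L(E+i\eta)$ is the Poisson integral of $L|_\R$. Since $(j+1)\tau(H^jV)=\tau(\partial_xH^{j+1})=0$, we have
\begin{equation}\label{eq:flow}
\tau(f(H)V)=0\qquad\text{for every continuous }f.
\end{equation}

Left and right multiplication by $H$ are commuting self-adjoint operators on $L^2(\tau)$. By the mean ergodic theorem, the limit
\[
\oV=\lim_{b\to\infty}\frac1b\int_0^be^{itH}Ve^{-itH}\,dt
\]
exists in $L^2(\tau)$. It is self-adjoint, has norm at most $\Lambda$, and commutes with $H$. Thus \eqref{eq:nu} defines a measure $0\leq\nu\leq\Lambda N$, and $\mult$ is the density of its absolutely continuous part. Let $\varpi$ be the joint spectral measure of the vector $V-\oV$:
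\[
\|f(H)(V-\oV)g(H)\|_2^2=\iint|f(s)|^2|g(s')|^2\,d\varpi(s,s').
\]
This finite measure gives no mass to the diagonal, because $\oV$ is the projection of $V$ onto the spectral subspace of the diagonal.

\medskip
\noindent\textbf{Standing assumption.} Until Section~\ref{sec:end}, we suppose that $J\subset\Sigma$ is an open interval and that $\mathcal P=\{E\in J:L(E)>0\}$ has positive Lebesgue measure. We set
\begin{equation}\label{eq:r}
r=\Bigl\lfloor\operatorname*{ess\,inf}_{\mathcal P}\mult\Bigr\rfloor.
\end{equation}

\begin{lemma}\label{lem:G}
There are a compact set $\G\subset\mathcal P$ of positive measure and constants $K\geq1$, $r'<r+1$ with the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item $L|_\G$ is continuous. In particular, $L_*:=\min_\G L>0$.
\item $N([E-t,E+t])\leq Kt$ for $E\in\G$ and $t>0$.
\item The distribution functions of $N$ and $\nu$ are differentiable at the points of $\G$, uniformly over $\G$, with derivatives at most $K$ and $r'$, respectively.
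\item $t^{-1}\varpi([E-t,E+t]^2)\to0$ as $t\to0$, uniformly for $E\in\G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varpi_j$ be the first marginal of the restriction of $\varpi$ to $\{|s-s'|\leq1/j\}$. Its mass decreases to zero, so its density decreases to zero almost everywhere. The upper limit in (G4) is at most twice this density, so it vanishes almost everywhere. Choose $r'<r+1$ such that $\mult\leq r'$ on a subset of $\mathcal P$ of positive measure. On that subset, apply the Lebesgue differentiation theorem and the theorems of Egorov and Lusin.
\end{proof}

\section{Resolvent decay}
In this section $E\in\G$ and $q$ is a large denominator. All estimates are uniform in $E$ and $x$. Let $S_{z,m}(x)$ be the $m$-step transfer matrix at energy $z$. Furman's theorem \cite{Fu} states that $\limsup_m m^{-1}\sup_x\log\|S_{E,m}(x)\|\leq L(E)$. A strict bound at one value of $m$ persists for nearby complex energies. Hence submultiplicativity, compactness and (G1) give
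\begin{equation}\label{eq:upper}
\|S_{z,m}(x)\|\leq e^{mL(E)+o(q)},\qquad 0\leq m\leq q,\quad|z-E|\leq q^{-1/2}.
\end{equation}

Put $f_m(z)=\det(z-H_x^{[1,m]})$, and let $\mu_x$ be the eigenvalue counting measure of $H_x^{[1,q]}$. The next lemma is in the spirit of the eigenvalue counting in \cite{JK}.

\begin{lemma}\label{lem:count}
Both $\mu=\mu_x$ and $\mu=qN$ satisfy
\begin{equation}\label{eq:count}
\mu([E-t/q,E+t/q])\leq C(1+t),\qquad t>0.
\end{equation}
If $|z-E|\leq\kappa/q$ and $\eta=|\Im z|>0$, then
\begin{equation}\label{eq:lower}
\min\{\log|f_q(z)|,\;qL(z)\}\geq qL(E)-C_\kappa\log(1/\eta).
\end{equation}
\end{lemma}
\begin{proof}
Compare $H_x^{[1,q]}$ with the operator of frequency $p/q$ on $\Z/q\Z$. They differ by a term of rank two and a term of norm at most $\Lambda/q$. The eigenvalues of the second operator are $1/q$-periodic and $\Lambda$-Lipschitz in $x$. Hence $n(s,x)=\mu_x((-\infty,s])$ satisfies $n(s,x)\leq n(s+3\Lambda/q,x')+4$ for all $x,x'$. Cutting a long interval into blocks of length $q$ shows that $|\int n(s,x)\,dx-qN(s)|\leq2$. Therefore
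\begin{equation}\label{eq:disc}
qN(s-3\Lambda/q)-6\leq n(s,x)\leq qN(s+3\Lambda/q)+6.
\end{equation}
With (G2), this gives \eqref{eq:count}.

Let $z_0=E+i/q$. Summing \eqref{eq:count} over dyadic scales gives
\begin{equation}\label{eq:dyadic}
\int\frac{d\mu(s)}{q|s-z_0|}\leq C\log q.
\end{equation}
Integration by parts, \eqref{eq:disc} and \eqref{eq:dyadic} now yield
\[
\bigl|\log|f_q(z_0)|-qL(z_0)\bigr|\leq\int\frac{|n(s,x)-qN(s)|}{|s-z_0|}\,ds\leq C\log q.
\]
Also $L(z_0)\geq L(E)$. It remains to pass from $z_0$ to $z$. The ratio $|z-s|/|z_0-s|$ is at least $\eta$ on $\{q|s-z_0|\leq2\kappa+2\}$, a set of bounded $\mu$-mass. Elsewhere it is at least $\exp(-(2\kappa+2)/(q|s-z_0|))$. Since $\log q\leq C_\kappa\log(1/\eta)$, \eqref{eq:dyadic} gives \eqref{eq:lower}.
\end{proof}

\begin{proposition}\label{prop:decay}
For all $\kappa,\varepsilon>0$ there is $\delta>0$ such that the following holds for large $q$. If $|z-E|\leq\kappa/q$ and $\eta=|\Im z|\geq e^{-\delta q}$, then
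\begin{gather}
|\langle\delta_j,(H_x-z)^{-1}\delta_l\rangle|\leq e^{-L_*|j-l|/2}\qquad\text{for }|j-l|\geq\varepsilon q,\label{eq:decay}\\
\operatorname{Leb}\{s\in\R:|s-\Re z|\leq\eta,\ L(s)=0\}\leq\varepsilon\eta.\label{eq:zeroset}
\end{gather}
\end{proposition}
\begin{proof}
We may assume $\Im z>0$ and $\varepsilon<1/4$. Let $u\ne0$ solve $H_xu=zu$ and be square summable at $+\infty$. Constancy of the Wronskian gives $f_mu_m-f_{m-1}u_{m+1}=u_0$. We have
\[
\Im(f_m/f_{m-1})\geq\eta,\qquad |f_m/f_{m-1}|\leq C/\eta,\qquad \Im(u_{m+1}/u_m)<0.
\]
Hence $|u_0/u_m|\geq\eta|f_{m-1}|$. For $1\leq m\leq q$, \eqref{eq:upper} gives $|f_q|\leq C\eta^{-1}e^{(q-m)L(E)+o(q)}|f_{m-1}|$. By \eqref{eq:lower},
\[
|u_m/u_0|\leq\eta^{-C_\kappa}e^{-mL(E)+o(q)}.
\]
For $l>j$, the left side of \eqref{eq:decay} is at most $\eta^{-1}|u_l/u_j|$. Divide $[j,l]$ into pieces of length between $\varepsilon q$ and $q$, and apply the last bound to each piece. This proves \eqref{eq:decay} for small $\delta$.

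Let $Z$ be the set in \eqref{eq:zeroset}. Its harmonic measure from $z$ is at least $\operatorname{Leb}(Z)/(2\pi\eta)$. By \eqref{eq:upper}, $L(s)\leq L(E)+o(1)$ for $|s-E|\leq q^{-1/2}$. The other $s$ contribute $o(1)$ to the Poisson integral. Thus
\[
L(E)-C_\kappa\delta\leq L(z)\leq L(E)\Bigl(1-\frac{\operatorname{Leb}(Z)}{2\pi\eta}\Bigr)+o(1),
\]
which gives \eqref{eq:zeroset} for small $\delta$.
\end{proof}

\section{The scaling limit}
To avoid repeated extraction of subsequences, fix a free ultrafilter on $\mathbb N$. From now on, limits in $n$, the symbols $o$ and $O$, and the words ``for large $n$'' refer to this ultrafilter. We use the usual diagonal argument freely: a statement that holds for large $n$ for each $\varepsilon>0$ also holds with some $\varepsilon_n\to0$.

A \emph{scale} is a sequence $(q_n,E_n)$, where $q_n\to\infty$ are denominators and $E_n\in\G$. A \emph{phase} is a sequence $x=(x_n)$ in $\T$. We usually omit the index $n$. Given a scale, put
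\[
\hH_x=q(H_x-E),\qquad R_x=(\hH_x-i)^{-1}.
\]
Let $\HH$ consist of the bounded sequences $\psi=(\psi_n)$ in $\ell^2(\Z)$ that are supported within distance $o(q)$ of the origin, modulo null sequences. With the inner product $\lim\langle\psi_n,\psi_n'\rangle$, it is a closed subspace of the ultrapower of $\ell^2(\Z)$, hence a Hilbert space.

Call a bounded sequence of operators \emph{local} if it differs by $o(1)$ in norm from a sequence of band matrices of width $o(q)$. Local sequences form a $C^*$-algebra, which acts on $\HH$. For every phase $x$, the sequence $V_x$ is local, and so is $R_x$ by \eqref{eq:decay}. Hence $f(\hH_x)$ is local for every $f\in C_0(\R)$.

\begin{lemma}\label{lem:loc}
Let $Y$ and $Z=Z^*$ be local, and let $\psi_n\in\ell^2(\Z)$ be unit vectors with $Y\psi\to0$. Then there are normalized restrictions $\psi_n'$ of $\psi_n$ to intervals of length $o(q)$ such that
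\[
Y\psi'\to0,\qquad\lim\langle\psi',Z\psi'\rangle\geq\lim\langle\psi,Z\psi\rangle.
\]
\end{lemma}
\begin{proof}
We may assume that $Y,Z$ have band width $1\leq l=o(q)$. Choose integers $b$ with $l/b\to0$ and $b/q\to0$. Among the $b$ partitions of $\Z$ into intervals $I$ of length $b$, there is one for which $\psi$ has mass $O(l/b)$ within distance $2l$ of the cuts. For this partition,
\[
\sum_I\|Y\one_I\psi\|^2=o(1),\qquad\sum_I\langle\one_I\psi,Z\one_I\psi\rangle=\langle\psi,Z\psi\rangle+o(1).
\]
If $\varepsilon_n\to0$ slowly, the intervals with $\|Y\one_I\psi\|>\varepsilon_n\|\one_I\psi\|$ carry mass $o(1)$. Among the others, take one on which the Rayleigh quotient of $Z$ is almost maximal.
\end{proof}

In applications, $Y$ and $Z$ are built from $H_x$. We then choose $m\in\operatorname{supp}\psi'$ and regard $T^m\psi'$ as a vector of $\HH$ at the phase $x+m\alpha$.

The operator induced by $R_x$ on $\HH$ is normal, and its spectrum lies in $\{(e-i)^{-1}:e\in\R\}\cup\{0\}$. Let $\HH_x$ be the closure of its range, and $P_x$ the projection onto $\HH_x$. There is then a self-adjoint operator $A_x$ on $\HH_x$ such that $f(\hH_x)$ induces $f(A_x)P_x$ for every $f\in C_0(\R)$. Let $D_x$ be the compression to $\HH_x$ of the operator induced by $V_x$.

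\begin{lemma}\label{lem:pencil}
\begin{enumerate}
\item For $t\in\R$ we have $\HH_{x+t/q}=\HH_x$, $D_{x+t/q}=D_x$ and
\[
A_{x+t/q}=A_x+tD_x.
\]
\item A vector of $\HH$ lies in $\ker(A_x-e)$ if and only if it has a representative $\psi$, supported within distance $o(q)$ of the origin, with $(\hH_x-e)\psi\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:C1} and the resolvent identity, the induced operators satisfy
\[
R_x-R_{x+t/q}=tR_xV_xR_{x+t/q}=tR_{x+t/q}V_xR_x.
\]
So the two ranges agree, and $(A_x+tD_x-i)R_{x+t/q}=P_x$. This proves (1).

A vector $\psi$ lies in $\ker(A_x-e)$ exactly when $\psi=(e-i)R_x\psi$ in $\HH$. This gives the ``if'' part of (2). Conversely, for such $\psi$ we have $(\hH_x-e)R_x\psi=\psi-(e-i)R_x\psi\to0$. By \eqref{eq:decay}, we can truncate $(e-i)R_x\psi$ at distance $o(q)$ with error $o(1/q)$. Since $\|\hH_x\|=O(q)$, the truncation is the required representative.
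\end{proof}

Two phases $x,y$ are \emph{equivalent} if $y=x+m\alpha+o(1/q)$ for integers $m=o(q)$. In that case $T^m$ identifies $(A_x,D_x)$ with $(A_y,D_y)$. For $0<\delta<1/4$, define the \emph{tube}
\[
\mathcal T_\delta(x)=\{x+m\alpha+t/q:\ |m|\leq\delta q,\ |t|\leq\delta\}\subset\T.
\]
By \eqref{eq:cf}, its parametrization by $(m,t)$ is injective. The tubes of finitely many inequivalent phases $x^i$ are disjoint for large $n$, once $\delta$ is small.

For such phases and $\delta$, let $(\psi^{ij})_j$ be a finite orthonormal family in $\HH$ for each $i$. Let $Y\geq0$ be built from $V$ and $C_0$ functions of $\hH$ by algebraic operations and continuous functional calculus. Integrating $\langle\delta_0,Y_x\delta_0\rangle$ over the tubes only, and using covariance, we get
\begin{equation}\label{eq:tube}
\lim q\,\tau(Y)\geq\sum_{i,j}\int_{-\delta}^{\delta}\langle\psi^{ij},Y_{x^i+t/q}\,\psi^{ij}\rangle_\HH\,dt.
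\end{equation}
The limit passes under the integral because the integrands are equicontinuous in $t$.

\begin{proposition}\label{prop:lines}
For every scale, the following hold.
\begin{enumerate}
\item Each $A_x$ has compact resolvent and commutes with $D_x$.
\item Every eigenvalue $s$ of $D_x$ satisfies $|s|\geq1/K$.
\item If $x^1,\dots,x^p$ are inequivalent, then $\sum_i\dim\ker A_{x^i}\leq r$.
\item There are phases $x^\pm$ and unit vectors $\psi^\pm\in\ker A_{x^\pm}$ with $D_{x^\pm}\psi^\pm=s_\pm\psi^\pm$ and $s_-<0<s_+$.
\end{enumerate}
\end{proposition}
\begin{proof}
Below, $f$ and $g$ are nonnegative, continuous and compactly supported. By (G3) and (G4),
\begin{equation}\label{eq:three}
\lim q\,\tau(f(\hH))\leq K\!\int\! f,\quad
\lim q\,\tau(f(\hH)|\oV|)\leq r'\!\int\! f,\quad
q\|f(\hH)(V-\oV)g(\hH)\|_2^2\to0.
\end{equation}

(1) Let $f=1$ on $[-2b-2\Lambda,2b+2\Lambda]$. A unit vector $\psi$ in the spectral subspace of $A_x$ for $[-b,b]$ satisfies $\langle\psi,f(A_x+tD_x)\psi\rangle\geq3/4$ for $|t|\leq1$. By \eqref{eq:tube} and \eqref{eq:three}, that subspace is finite-dimensional.

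If $f$ and $g$ have disjoint supports, then $f(\hH)\oV g(\hH)=0$. Apply \eqref{eq:tube} to $Y=|f(\hH)Vg(\hH)|^2$. The left side vanishes by \eqref{eq:three}, and continuity at $t=0$ gives $f(A_x)D_xg(A_x)=0$. So $D_x$ preserves the eigenspaces of $A_x$.

(2) For a joint eigenvalue $(e,s)$ of $(A_x,D_x)$, we obtain $\int_{-\delta}^\delta f(e+st)\,dt\leq K\int f$ for every $f$. Hence $|s|\geq1/K$.

(3) Take $f\neq0$ supported in $[-\delta/K,\delta/K]$, and $g=1$ on this interval. Put
\[
Y=f(\hH)\,\bigl|g(\hH)Vg(\hH)\bigr|\,f(\hH).
\]
Choose for $(\psi^{ij})_j$ an eigenbasis of $D_{x^i}$ in $\ker A_{x^i}$. A vector with eigenvalue $s$ contributes $\int_{-\delta}^\delta f(st)^2|s|\,dt=\int f^2$ to \eqref{eq:tube}. Self-adjoint elements satisfy $\||X|-|X'|\|_2\leq\|X-X'\|_2$. So \eqref{eq:three} and the Cauchy--Schwarz inequality allow us to replace $V$ by $\oV$ in $\lim q\,\tau(Y)$. This limit is therefore at most $r'\int f^2$, and $r'<r+1$.

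(4) Since $E_n\in\Sigma$, there are unit vectors with $(R_x-i)\psi\to0$. By Lemma~\ref{lem:loc}, $\ker A_y\ne0$ for some phase $y$. Thus $\lim q\,\tau(f(\hH)^2)>0$ if $f(0)>0$, by \eqref{eq:tube}.

Suppose $D_x\geq1/K$ for every phase $x$, and take $g=1$ on $\operatorname{supp}f$. By Lemma~\ref{lem:loc}, $g(\hH_x)(V_x-1/K)g(\hH_x)\geq-o(1)$ uniformly in $x\in\T$. Then $\lim q\,\tau(f(\hH)Vf(\hH))>0$, contrary to \eqref{eq:flow}. So some joint eigenvalue $(e,s)$ has $s<0$, and likewise some has $s>0$. Replacing $x$ by $x-e/(sq)$ makes $e=0$.
\end{proof}

We call a unit vector $\psi\in\ker A_x$ with $D_x\psi=s\psi$ a \emph{branch} of slope $s$ at the phase $x$. It is an eigenvector of $A_{x+t/q}$ with eigenvalue $st$.

\section{Crossings at every frequency}

\begin{proposition}\label{prop:cross}
There are a scale and a phase $x$ such that $D_x$ is indefinite on $\ker A_x$.
\end{proposition}

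\begin{proof}
An \emph{$\varepsilon$-crossing} consists of a denominator $q>1/\varepsilon$, an energy $E\in\G$, a point $x\in\T$, and unit vectors $\psi^\pm$ supported in $[-\varepsilon q,\varepsilon q]$, such that
\[
\|q(H_x-E)\psi^\pm\|\leq\varepsilon,\qquad\pm\langle\psi^\pm,V_x\psi^\pm\rangle\geq\frac1{2K}.
\]
A sequence of $1/n$-crossings proves the proposition. So we fix $\varepsilon>0$ and construct an $\varepsilon$-crossing.

By Egorov's theorem, there is a set $\G'\subset\G$ of positive measure on which $\operatorname{Leb}([E-t,E+t]\setminus\G)/t\to0$ uniformly. It suffices to find a scale with $E_n\in\G'$, and branches $\psi^\pm$ of slopes $s_-<0<s_+$, at phases satisfying
\begin{equation}\label{eq:near}
x^-=x^++m\alpha+b/q,\qquad |m|\leq\varepsilon q/2,\quad b=O(1).
\end{equation}
Indeed, at the phase $x^++t/q$, the vectors $\psi^+$ and $T^{-m}\psi^-$ are approximate eigenvectors of $\hH$ with eigenvalues $s_+t$ and $s_-(t-\lim b)$. For one value of $t$, both equal the same number $e$. Since $E_n\in\G'$, there is a point of $\G$ within $o(1/q)$ of $E_n+e/q$. This gives an $\varepsilon$-crossing for large $n$.

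If $\alpha$ has bounded partial quotients, then $\{m\alpha:|m|\leq\varepsilon q/2\}$ is $C_\varepsilon/q$-dense in $\T$. So \eqref{eq:near} follows from Proposition~\ref{prop:lines}(4).

Otherwise, choose consecutive denominators $q'_n<q_n$ tending to infinity, with $q_n/q_n'\to\infty$. Let $E_*\in\G'$ be a density point of $\G'$. We locate a crossing at the coarse scale $(q_n',E_*)$ and transfer it to a scale with denominators $q_n$.

\smallskip
\emph{Step 1: the coarse lines.}
For a phase $y$, set $u(y)=\lim q'y\in\T$. By \eqref{eq:cf}, phases that are equivalent at the coarse scale have the same $u$. By Proposition~\ref{prop:lines}(3), the coarse branches therefore give only finitely many pairs $(u_j,s_j)$ of a value of $u$ and a slope. By Lemma~\ref{lem:pencil}, if $(e,s)$ is a joint eigenvalue at the coarse scale and phase $y$, then
\begin{equation}\label{eq:coarse}
s=s_j\quad\text{and}\quad u(y)=u_j+e/s_j\qquad\text{for some }j.
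\end{equation}
Two of the lines $e\mapsto u_j+e/s_j\in\T$ with different slopes meet at a nonempty discrete set of levels $e$. Take two lines with slopes $s_-<0<s_+$. Choose $e$ close to a level where they meet, but outside all these discrete sets. Let $u_\pm$ be their positions at the level $e$. We can arrange that $\|u_+-u_-\|_\T<\varepsilon/20$. Then choose $0<\delta<\varepsilon/20$ such that every line passing within $2\delta$ of $u_\pm$ at the level $e$ has slope $s_\pm$. Finally, choose $E_n\in\G'$ with $q'(E_n-E_*)\to e$.

Fix a sign, and write $s=s_\pm$, $u=u_\pm$, $E=E_n$, and $R'_x=(q'(H_x-E)-i)^{-1}$. Suppose that a phase $x$ and unit vectors $\psi$ satisfy
\begin{equation}\label{eq:admissible}
\|(H_x-E)\psi\|=o(1/q'),\qquad\|q'(x+m\alpha)-u\|_\T\leq2\delta\quad\text{for all }m\in\operatorname{supp}\psi.
\end{equation}
We claim that
\begin{equation}\label{eq:pure}
R_x'(V_x-s)\psi\to0,\qquad\langle\psi,V_x\psi\rangle\to s.
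\end{equation}
If the first assertion failed, we could apply Lemma~\ref{lem:loc} at the coarse scale, with $Y=R_x'-i$ and $Z=|R'_x(V_x-s)|^2$. This would give a phase $y$ with $\|u(y)-u\|_\T\leq2\delta$ such that $D_y\ne s$ on $\ker(A_y-e)$, contrary to \eqref{eq:coarse}. The second assertion follows from the first, since $(R_x')^*\psi+i\psi\to0$.

\smallskip
\emph{Step 2: improving the error to $O(1/q)$.}
The chosen coarse line gives a phase $x$ with $u(x)=u$, and unit vectors $\psi$ supported in $[-q',q']$, with $\|(H_x-E)\psi\|\leq\sigma_0=o(1/q')$. We halve the error repeatedly. Suppose $\psi$ is a unit vector supported in $[-l,l]$, with $\|(H_x-E)\psi\|\leq\sigma\leq\sigma_0$.

Fix finitely many smooth functions $h_j\geq0$, each supported in a subinterval of $[-3,3]$ of length $1/10$, whose sum is $1$ on $[-2,2]$. For some $j$, the norm of $\varphi=h_j((H_x-E)/\sigma)\psi$ is at least an absolute constant. Moreover $\|(H_x-E')\varphi\|\leq\sigma\|\varphi\|/10$ for some $E'$ with $|E'-E|\leq3\sigma$.

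Let $b_0$ be a large absolute constant. Let $\zeta$ equal $1$ on $[-l,l]$ and decrease linearly to $0$ over a distance $b_0/\sigma$. Then
\[
\|[\zeta,H_x]\|\leq2\sigma/b_0,\qquad
\|(1-\zeta)\varphi\|\leq\|[\zeta,h_j((H_x-E)/\sigma)]\|\leq C/b_0.
\]
So $\varphi_1=\zeta\varphi/\|\zeta\varphi\|$ satisfies $\|(H_x-E')\varphi_1\|\leq\sigma/8$. Put
\[
t=(E-E')/s,\qquad w=R_x'(V_x-s)\varphi_1,\qquad\varphi_2=\varphi_1-tq'w.
\]
Then $|t|\leq3K\sigma$. As long as $\varphi_1$ satisfies the support condition in \eqref{eq:admissible}, \eqref{eq:pure} gives $\|w\|=o(1)$. This bound is uniform over the steps, since \eqref{eq:pure} holds for all sequences. We have
\[
H_{x+t}-E=(H_x-E')+t(V_x-s)+o(\sigma),\qquad q'(H_x-E)w=(V_x-s)\varphi_1+iw.
\]
Since $t^2q'=o(\sigma)$, it follows that
\[
(H_{x+t}-E)\varphi_2=(H_x-E')\varphi_1-itw+o(\sigma).
\]
Also $\varphi_2=\varphi_1+o(1)$. Cut off $\varphi_2$ over a further distance $b_0/\sigma$, and normalize. We obtain a unit vector at the phase $x+t$ with error at most $\sigma/2$, supported in $[-l-2b_0/\sigma,l+2b_0/\sigma]$.

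Perform this step with $\sigma=\sigma_0,\sigma_0/2,\dots$, as long as $\sigma\geq8b_0/(\delta q)$. The phase moves by $O(\sigma_0)=o(1/q')$ in total. The supports stay in $|m|\leq q'+\delta q/2\leq\delta q$. By \eqref{eq:cf}, the support condition in \eqref{eq:admissible} holds throughout. We end with a phase $x$ and unit vectors $\psi$ such that
\[
u(x)=u,\qquad\operatorname{supp}\psi\subset[-\delta q,\delta q],\qquad\|(H_x-E)\psi\|=O(1/q).
\]

\smallskip
\emph{Step 3: the fine branches.}
At the scale $(q_n,E_n)$, the last bound gives $\lim\|R_x\psi\|>0$. By Lemma~\ref{lem:loc}, $\HH_{x+m\alpha}\neq0$ for some $|m|\leq\delta q$. Shifting this phase by $O(1/q)$, we find a branch at a phase $x^\pm$ with $\|u(x^\pm)-u_\pm\|_\T\leq\delta$. Its representative from Lemma~\ref{lem:pencil}(2) satisfies \eqref{eq:admissible}. By \eqref{eq:pure}, its slope is $s_\pm$.

We can now write $x^--x^+=(j+\theta)/q'$, with $j\in\Z$ and $|\theta|\leq\varepsilon/5$. Let $p'/q'$ be the convergent, and $\beta=q'\alpha-p'$. Then $1/(2q)<|\beta|<1/q$. Choose $m$ with $mp'\equiv j\pmod{q'}$ and $|m-\theta/\beta|\leq q'$. Then
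\[
|m|\leq2\varepsilon q/5+q'\leq\varepsilon q/2,\qquad\|x^--x^+-m\alpha\|_\T\leq|\beta|<1/q.
\]
This is \eqref{eq:near}.
\end{proof}

\section{Loss of multiplicity}
Fix the scale given by Proposition~\ref{prop:cross}. By Proposition~\ref{prop:lines}, only finitely many classes of phases have $\ker A_x\ne0$. Let $x^1,\dots,x^p$ represent all of them. Let $D_i$ be the restriction of $D_{x^i}$ to $\ker A_{x^i}$, and let $r_i$ be its size. The $D_i$ are invertible, at least one is indefinite, and $\sum r_i\leq r$.

Fix $0<\delta<1/8$ such that the tubes $\mathcal T_{2\delta}(x^i)$ are disjoint. Define the subsets of $\Z$
\[
B=[-\delta q,\delta q],\qquad B'=[-\delta q/2,\delta q/2],\qquad W=B\setminus[-\delta q/4,\delta q/4].
\]
The constant $c>0$ below does not depend on $n$ and may decrease from line to line.

\begin{lemma}\label{lem:cluster}
There is $0<a<\delta$ such that, for each $i$, there are isometries $U_i(t):\C^{r_i}\to\ell^2(B')$, of class $C^1$ in $|t|\leq a$, with the following properties. Put
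\[
Q_i(t)=U_i(t)U_i(t)^*,\qquad M_i(t)=U_i(t)^*\hH_{x^i+t/q}U_i(t).
\]
Then, uniformly in $t$:
\begin{enumerate}
\item $U_i(t)=U_i(0)+o(1)$, and the columns of $U_i(0)$ represent a basis of $\ker A_{x^i}$;
\item $[\hH_{x^i+t/q},Q_i(t)]=O(e^{-cq})$;
\item $M_i'=U_i^*V_{x^i+t/q}U_i+O(e^{-cq})$, and $M_i(t)\to tD_i$ in $C^1$;
\item the eigenvalues of $M_i(t)$ are simple and separated by at least $e^{-o(q)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\hH(t)=\hH_{x^i+t/q}$. We first show that unit vectors $\psi$ supported in $B$, with $\hH(0)\psi\to0$, define an element of $\ker A_{x^i}$. Otherwise they have positive limiting mass in $\{|m|\geq\varepsilon q\}$ for some $\varepsilon>0$. Apply Lemma~\ref{lem:loc} with $Z$ the indicator of this set. It gives $\ker A_{x^i+m\alpha}\ne0$ with $\varepsilon q\leq|m|\leq\delta q$. But this phase is equivalent to no $x^j$, by the choice of $\delta$.

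In particular, there is $c_0>0$ with $\|\hH(0)\psi\|\geq2c_0\|\psi\|$ for $\psi$ supported in $W$. By \eqref{eq:count} and a finite rank comparison, $\hH(0)^B$ has a bounded number of eigenvalues in $[-1,1]$. After decreasing $c_0$, each of its eigenvalues is $o(1)$ or has modulus at least $2c_0$. Choose $a$ with $\Lambda a<c_0/8$. For $|t|\leq a$,
\begin{equation}\label{eq:buffer}
\|\hH(t)\psi\|\geq c_0\|\psi\|\qquad\text{if }\operatorname{supp}\psi\subset W.
\end{equation}
Also, each eigenvalue of $\hH(t)^B$ has modulus at most $c_0/4$ or at least $c_0$. Let $\Pi(t)$ be the spectral projection for the first group. It is $C^1$, with bounded rank and bounded derivative.

Let $u\in\Ran\Pi(t)$ be a unit eigenvector with eigenvalue $\lambda$. Let $m$ be a site within distance $1$ of an endpoint of $B'$. Put $g=(\hH(t)-\lambda-i\eta)^{-1}\delta_m$, where $\eta=e^{-\delta'q}$ and $\delta'>0$ is small. By \eqref{eq:decay},
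\[
(\hH(t)-\lambda-i\eta)\one_Wg=\delta_m+O(e^{-cq}).
\]
So $\|\one_Wg\|=O(1)$, by \eqref{eq:buffer}. Take the inner product with $u$. Since $(\hH(t)-\lambda)u$ vanishes on $W$, we get $u_m=O(e^{-cq})$.

Consequently $(\hH(t)-\lambda)\one_{B'}u=O(e^{-cq})$, and hence $[\Pi,\one_{B'}]=O(e^{-cq})$. Let $Q_i$ be the spectral projection of $\one_{B'}\Pi\one_{B'}$ for $[1/2,1]$. Then $Q_i=\one_{B'}\Pi+O(e^{-cq})$. It is $C^1$ with bounded derivative, and it satisfies (2).

By the first paragraph, $\Ran Q_i(0)$ represents a subspace of $\ker A_{x^i}$. Conversely, a branch of slope $s$ at $x^i$ is an approximate eigenvector of $\hH(t)$, supported in $B'$, with eigenvalue $|st|\leq c_0/8$. So it lies within $o(1)$ of $\Ran Q_i(t)$, uniformly in $t$. As the rank of $Q_i(t)$ is constant, it equals $r_i$, and $Q_i(t)=Q_i(0)+o(1)$.

Choose an isometry $U_i(0)$ onto $\Ran Q_i(0)$ and solve $U_i'=Q_i'U_i$. This is the parallel frame of $\Ran Q_i$, and $Q_iU_i'=0$. Thus
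\[
(U_i(0)^*U_i)'=U_i(0)^*(1-Q_i)U_i'=o(1),
\]
which proves (1). By (2), $(U_i')^*\hH U_i=O(e^{-cq})$. Together with (1) and \eqref{eq:C1}, this proves (3).

For (4), let $\varphi,\widetilde\varphi\in\Ran Q_i(t)$ be orthonormal eigenvectors of $M_i(t)$, with eigenvalues $\lambda,\widetilde\lambda$. They solve $H_{x^i+t/q}\varphi=(E+\lambda/q)\varphi$ up to $\ell^2$ errors at most $\gamma=|\lambda-\widetilde\lambda|+e^{-cq}$. We may assume $\gamma\leq1$. Summing the increments of their Wronskian from $-\infty$ gives $|\varphi_1\widetilde\varphi_0-\varphi_0\widetilde\varphi_1|\leq2\gamma$. So some unit combination $\psi$ satisfies $|\psi_0|^2+|\psi_1|^2\leq2\gamma$. Propagating by the transfer matrices, we get $\|\one_{[-l,l]}\psi\|\leq e^{Cl}\sqrt\gamma$ for $l\geq1$. By (1), the left side tends to $1$ for some $l=o(q)$. Hence $\gamma\geq e^{-o(q)}$, which proves (4).
\end{proof}

For $x\in\T$, let
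\[
Q_x=\sum T^{-m}Q_i(t)T^m,
\]
where the sum runs over all $(i,m,t)$ with $x+m\alpha=x^i+t/q$ and $|t|\leq a$. The boxes $m+B$ in this sum are disjoint, by the choice of the tubes. Thus $Q$ is a covariant projection, it is local, and $[\hH,Q]=O(e^{-cq})$.

\begin{lemma}\label{lem:complete}
There is $c_1>0$ such that, for large $n$, we have $\|\hH_x\psi\|\geq c_1\|\psi\|$ for all $x\in\T$ and $\psi\in\ker Q_x$.
\end{lemma}
\begin{proof}
Otherwise, apply Lemma~\ref{lem:loc} with $Y=|R_x-i|^2+Q_x$. It gives a phase $y$ and a unit vector in $\ker A_y$ that is annihilated by $Q_y$. But $y$ is equivalent to some $x^i$. By Lemma~\ref{lem:cluster}(1), $Q_y$ is the identity on $\ker A_y$.
\end{proof}

\begin{proposition}\label{prop:drop}
There are $0\leq\chi\in C_c^\infty(\R)$ with $\int\chi=1$, and sequences $e\to0$, $\rho\to0$ with $\rho\geq e^{-o(q)}$, such that
\[
\lim\frac q\rho\int\chi\Bigl(\frac{q(s-E)-e}{\rho}\Bigr)\,d\nu(s)\leq r-2.
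\]
\end{proposition}
\begin{proof}
Let $\lambda_{ij}(t)$ be the eigenvalues of $M_i(t)$, and let $\varphi_{ij}(t)\in\Ran Q_i(t)$ be the corresponding unit vectors. Lemma~\ref{lem:zoom} gives $\chi,e,\rho$ as in the statement, such that $h(\lambda)=\chi((\lambda-e)/\rho)$ satisfies
\begin{equation}\label{eq:finite}
\lim\frac1\rho\sum_{i,j}\int_{-a}^ah(\lambda_{ij})\,|\lambda_{ij}'|\,dt\leq r-2.
\end{equation}
Put $H^\flat=Q\hH Q+(1-Q)\hH(1-Q)$, so that $H^\flat=\hH+O(e^{-cq})$. On $\Ran Q$, this operator is a direct sum of copies of the $M_i(t)$. On $\ker Q$, it has no spectrum in $(-c_1/2,c_1/2)$. Since $\chi$ is smooth and $\rho\geq e^{-o(q)}$, we have $h(\hH)=h(H^\flat)+O(e^{-cq})$.

Let $\mathcal S=\operatorname{sgn}\oV$. It commutes with $H$, and $\|\mathcal S\|\leq1$. By the definition of $\oV$,
\[
\tau\bigl(h(\hH)|\oV|\bigr)=\tau\bigl(h(\hH)V\mathcal S\bigr)=\tau\bigl(h(H^\flat)V\mathcal S\bigr)+O(e^{-cq}).
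\]
The integrand defining the last trace vanishes outside the tubes. By covariance,
\begin{equation}\label{eq:unfold}
q\,\tau\bigl(h(H^\flat)V\mathcal S\bigr)=\sum_{i,j}\int_{-a}^ah(\lambda_{ij})\,\langle V\varphi_{ij},\mathcal S\varphi_{ij}\rangle\,dt,
\end{equation}
where the operators are taken at $x^i+t/q$.

Consider a term with $h(\lambda_{ij})\ne0$, so that $\lambda_{ij}=o(1)$. Because $\mathcal S$ commutes with $\hH$,
\[
(H^\flat-\lambda_{ij})\mathcal S\varphi_{ij}=O(e^{-cq}).
\]
Hence the component of $\mathcal S\varphi_{ij}$ in $\ker Q$ is $O(e^{-cq})$. By Lemma~\ref{lem:cluster}(4), so are its components along $\varphi_{ij'}$ for $j'\neq j$. Its components in the other boxes are orthogonal to $V\varphi_{ij}$, since $V$ is a multiplication operator. By Lemma~\ref{lem:cluster}(3),
\[
|\langle V\varphi_{ij},\mathcal S\varphi_{ij}\rangle|\leq|\langle V\varphi_{ij},\varphi_{ij}\rangle|+O(e^{-cq})=|\lambda_{ij}'|+O(e^{-cq}).
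\]
Insert this in \eqref{eq:unfold} and use \eqref{eq:finite}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:end}
Under the standing assumption, the function integrated in Proposition~\ref{prop:drop} is supported in $J$ for large $n$. Its support lies in an interval of length $C\rho/q\geq e^{-o(q)}$, within $o(1/q)$ of $E\in\G$. By \eqref{eq:zeroset}, all of this interval except a set of measure $o(\rho/q)$ belongs to $\mathcal P$. By \eqref{eq:r}, $\mult\geq r$ almost everywhere on $\mathcal P$. So the limit in Proposition~\ref{prop:drop} is at least $r$, a contradiction.

Thus $L=0$ almost everywhere on every open interval $J\subset\Sigma$. For each $E\in J$, the Poisson formula gives $0\leq L(E)\leq L(E+i\eta)\to0$ as $\eta\downarrow0$. So $L=0$ on $J$.

By Kotani theory \cite{Si83,DF}, for almost every $x$ the operator $H_x$ is reflectionless on $J$, and its half-line Weyl function $m_+(\cdot,x)$ extends to a holomorphic map $\C_+\cup J\cup\C_-\to\C_+$. Since $m_+(z,x)$ is continuous in $x$ for $z\in\C_+$, Montel's theorem gives such an extension for every $x$. Now
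\[
|\langle\delta_0,(H_x-z)^{-1}\delta_0\rangle|\leq\frac1{\Im m_+(z,x)},\qquad z\in\C_+.
\]
So the spectral measure of $\delta_0$ is absolutely continuous on $J$. By covariance, the same holds for every $\delta_m$.\qed

\subsection{Proof of Corollary~\ref{cor:main}}
By Theorem~\ref{thm:main}, the set in (1) lies in the boundary of $\Sigma$, which is nowhere dense. Under either hypothesis of (2), $\Sigma$ has empty interior, and so it is a Cantor set.

For (3), suppose that $\Sigma$ is a finite union of intervals. By Theorem~\ref{thm:main} and Kotani theory, some $H_x$ is reflectionless on $\Sigma$. If $\Sigma$ is one interval, its coefficients are constant. Otherwise we use the theta function representation of reflectionless finite-gap Jacobi matrices \cite[Chapters 8--9]{Te}. The coefficients are values of meromorphic functions on a Jacobian variety, along an orbit $w_m=w_0+mU$ on which the theta function $\Theta$ does not vanish. The squared off-diagonal coefficients are a constant multiple of
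\[
\Theta(w_m+U)\,\Theta(w_m-U)/\Theta(w_m)^2.
\]
Here they equal $1$. So this ratio is constant on the Zariski closure $X$ of the orbit, which is a coset of an algebraic subgroup.

Let $\Delta_m$ be the divisor of $\Theta(\cdot+mU)$ on $X$. Then $\Delta_{m+1}+\Delta_{m-1}=2\Delta_m$, so $\Delta_m=\Delta_0+m(\Delta_1-\Delta_0)$. All $\Delta_m$, $m\in\Z$, are effective, so $\Delta_1=\Delta_0$. Thus the support of $\Delta_0$ is invariant under the whole subgroup, and hence empty. Since the theta divisor is ample, $X$ is finite. So $v(x+m\alpha)$ is periodic in $m$, and $v$ is constant.\qed

\appendix
\section{Hermitian pencils}

\begin{lemma}\label{lem:zoom}
Let $D_1,\dots,D_p$ be invertible Hermitian matrices of total size $d$, at least one of them indefinite. Let $M_i=M_{i,n}$ be Hermitian matrix functions on $[-a,a]$ with $M_i(t)\to tD_i$ in $C^1$. Suppose that the eigenvalues $\lambda_{ij}(t)$ of each $M_i(t)$ are simple and separated by at least $\gamma=\gamma_n>0$. Then there are $0\leq\chi\in C_c^\infty(\R)$ with $\int\chi=1$, and sequences $e\to0$, $\rho\to0$ with $\rho\geq\gamma/2$, such that
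\begin{equation}\label{eq:zoom}
\lim\frac1\rho\sum_{i,j}\int_{-a}^a\chi\Bigl(\frac{\lambda_{ij}(t)-e}\rho\Bigr)|\lambda_{ij}'(t)|\,dt\leq d-2.
\end{equation}
\end{lemma}
\begin{proof}
The hypotheses force $p<d$. We fix $d$ and use downward induction on $p$. Let
\[
\rho=\min_{e,t_1,\dots,t_p}\ \max_i\|M_i(t_i)-e\|,
\]
and let $e,t_i$ be minimizers. Then $\rho\to0$, and $\rho\geq\gamma/2$ because some block has size at least two. The indefinite block forces $e\to0$, and then all $t_i\to0$. Set
\[
\widetilde M_i(t)=\rho^{-1}\bigl(M_i(t_i+\rho t)-e\bigr).
\]
We have $\widetilde M_i'=D_i+o(1)$ on the whole domain, and $\widetilde M_i(0)$ converges to some $B_i$. All eigenvalues of $\widetilde M_i(t)$ have modulus at least $c|t|-1$, so only bounded $t$ will matter. By minimality of $\rho$,
\begin{equation}\label{eq:nonscalar}
\text{there are no }b,t_1',\dots,t_p'\in\R\text{ with }B_i+t_i'D_i=b\text{ for all }i.
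\end{equation}

By Rellich's theorem \cite[Chapter II]{Ka}, the eigenvalues of $B_i+tD_i$ can be listed as real analytic functions $\mu_{ij}(t)$ on $\R$. The compression of $D_i$ to an eigenspace has as its eigenvalues the derivatives of the corresponding $\mu_{ij}$. For real $b$, consider the real polynomial of degree $d$
\[
F_b(t)=\prod_i\det(B_i+tD_i-b)=\prod_{i,j}(\mu_{ij}(t)-b).
\]

\emph{Case 1: some $F_b$ has a nonreal zero.}
Then $F_b$ has at most $d-2$ real zeros, with multiplicity, for all $b$ in an interval. Take $\chi$ supported in that interval. A change of variables gives
\[
\sum_{i,j}\int\chi(\mu_{ij})|\mu'_{ij}|\,dt\leq d-2.
\]
Outside a discrete set of $t$, the compression of $D_i$ to each eigenspace is scalar. There the derivatives of the ordered eigenvalues of $\widetilde M_i$ converge locally uniformly to those of $B_i+tD_i$. They are also uniformly bounded. This proves \eqref{eq:zoom}.

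\emph{Case 2: all zeros of every $F_b$ are real.}
Then no $\mu_{ij}$ has a critical point. Indeed, near such a point the equation $\mu_{ij}(t)=b$ would have a nonreal solution for a suitable real $b$. So each $\mu_{ij}$ is a diffeomorphism of $\R$. Letting $t\to+\infty$, we see that an indefinite block has both an increasing and a decreasing eigenvalue. They meet at some level $b$.

Consider all pairs $(i,t_*)$ with $\ker(B_i+t_*D_i-b)\ne0$. The dimensions of these kernels add up to $d$. The compressions $D_*$ of $D_i$ to them are invertible, and at least one is indefinite. Every $i$ occurs in some pair. By \eqref{eq:nonscalar}, some $i$ occurs twice. So there are more than $p$ pairs.

For each pair, restrict $\widetilde M_i(t_*+t)-b$ to its spectral subspace near $0$, for $|t|\leq a'$ with $a'$ small and fixed. In a parallel frame we obtain a matrix function $M_*$ with
\[
M_*(0)=o(1),\qquad M_*'(t)=D_*+O(|t|)+o(1).
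\]
Choose $a_n\to0$ so slowly that $M_*(0)=o(a_n)$ for all pairs. Then $a_n^{-1}M_*(a_nt)\to tD_*$ in $C^1[-1,1]$, and the eigenvalues of these matrices are separated by at least $\gamma/(\rho a_n)$.

Apply the induction hypothesis to them. It gives a window of relative width $\rho'\to0$, with $\rho'\geq\gamma/(2\rho a_n)$. In terms of $\widetilde M_i$, this window lies within $o(a_n)$ of $b$. All eigenvalues of $\widetilde M_i(t)$ that we have discarded are at distance at least $ca_n$ from $b$, so they do not contribute. The expression in \eqref{eq:zoom} is invariant under these rescalings. Hence \eqref{eq:zoom} holds with the width $\rho a_n\rho'\geq\gamma/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} F. Argentieri and A. Avila, in preparation; announced in \cite{GJY1,Li,LXZ}.

\bibitem{Av} A. Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. \textbf{215} (2015), 1--54.

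\bibitem{ABD} A. Avila, J. Bochi, and D. Damanik, \emph{Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts}, Duke Math. J. \textbf{146} (2009), 253--280.

\bibitem{AJ} A. Avila and S. Jitomirskaya, \emph{The Ten Martini Problem}, Ann. of Math. \textbf{170} (2009), 303--342.

\bibitem{ALS} A. Avila, Y. Last, and B. Simon, \emph{Bulk universality and clock spacing of zeros for ergodic Jacobi matrices with absolutely continuous spectrum}, Anal. PDE \textbf{3} (2010), 81--108.

\bibitem{BES} J. Bellissard, A. van Elst, and H. Schulz-Baldes, \emph{The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. \textbf{35} (1994), 5373--5451.

\bibitem{DF} D. Damanik and J. Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators I. General Theory}, Amer. Math. Soc., 2022.

\bibitem{El} L. H. Eliasson, \emph{Discrete one-dimensional quasi-periodic Schr\"odinger operators with pure point spectrum}, Acta Math. \textbf{179} (1997), 153--196.

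\bibitem{FV} Y. Forman and T. VandenBoom, \emph{Localization and Cantor spectrum for quasiperiodic discrete Schr\"odinger operators with asymmetric, smooth, cosine-like sampling functions}, arXiv:2107.05461.

\bibitem{Fu} A. Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{33} (1997), 797--815.

\bibitem{Ge} L. Ge, \emph{The Dry Ten Martini Problem for subcritical Type I operators}, preprint (2026), arXiv:2609.37438.

\bibitem{GJY1} L. Ge, S. Jitomirskaya, and J. You, \emph{The Robust Ten Martini Problem}, preprint (2026), arXiv:2609.15812.

\bibitem{GJY2} L. Ge, S. Jitomirskaya, and J. You, \emph{The Supercritical Ten Martini Problem}, preprint (2026), arXiv:2611.13068.

\bibitem{GWX} L. Ge, Y. Wang, and J. Xu, \emph{The Dry Ten Martini Problem for $C^2$ cosine-type quasiperiodic Schr\"odinger operators}, preprint (2025), arXiv:2503.06918.

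\bibitem{GS} M. Goldstein and W. Schlag, \emph{On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations}, Ann. of Math. \textbf{173} (2011), 337--475.

\bibitem{GSV} M. Goldstein, W. Schlag, and M. Voda, \emph{On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling}, Invent. Math. \textbf{217} (2019), 603--701.

\bibitem{HSY} R. Han, W. Schlag, and F. Yang, \emph{Cantor spectrum at a fixed Diophantine frequency}, preprint (2026), arXiv:2611.31904.

\bibitem{JK} S. Jitomirskaya and I. Kachkovskiy, \emph{All couplings localization for quasiperiodic operators with monotone potentials}, J. Eur. Math. Soc. \textbf{21} (2019), 777--795.

\bibitem{JS} S. Jitomirskaya and T. Stoiber, \emph{Large gaps and the ten martini problem for monotone quasiperiodic Schr\"odinger operators}, preprint (2026), arXiv:2611.21544.

\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

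\bibitem{Kl} S. Klein, \emph{Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function}, J. Funct. Anal. \textbf{218} (2005), 255--292.

\bibitem{Li} X. Li, \emph{Dry Ten Martini Problem in the Subcritical Type I Regime}, arXiv preprint (2026).

\bibitem{LWWZ} X. Li, D. Wang, Z. Wang, and Q. Zhou, \emph{Acceleration and gap collapse: effective dispersion in quasiperiodic Schr\"odinger operators}, preprint (2026), arXiv:2611.35528.

\bibitem{LXZ} X. Li, D. Xu, and Q. Zhou, \emph{Monotonicity, global symplectification and the stability of Dry Ten Martini Problem}, preprint (2026), arXiv:2601.02222.

\bibitem{Si83} B. Simon, \emph{Kotani theory for one dimensional stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{89} (1983), 227--234.

\bibitem{Si85} B. Simon, \emph{Almost periodic Schr\"odinger operators IV. The Maryland model}, Ann. Physics \textbf{159} (1985), 157--183.

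\bibitem{Sin} Ya. G. Sinai, \emph{Anderson localization for one-dimensional difference Schr\"odinger operator with quasiperiodic potential}, J. Statist. Phys. \textbf{46} (1987), 861--909.

\bibitem{Te} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.

\bibitem{WZ} Y. Wang and Z. Zhang, \emph{Cantor spectrum for a class of $C^2$ quasiperiodic Schr\"odinger operators}, Int. Math. Res. Not. (2017), no.~8, 2300--2336.

\end{thebibliography}
\end{document}
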